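\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{definition}
\newtheorem{ttt}{}[section]
\newtheorem{defi}[ttt]{Definition}
\newtheorem{nota}[ttt]{Notation}
\newtheorem{facts}[ttt]{Facts}
\newtheorem{cons}[ttt]{Construction}
\newtheorem{rem}[ttt]{Remark}
\newtheorem{ex}[ttt]{Example}
\theoremstyle{plain}
\newtheorem{lem}[ttt]{Lemma}
\newtheorem{prop}[ttt]{Proposition}
\newtheorem{coro}[ttt]{Corollary}
\newtheorem{theo}[ttt]{Theorem}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\coker}{coker}
\newcommand{\Kb}{{\overline K}}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\bO}{\mathbf O}
\newcommand{\Gm}{\mathbf G_m}
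\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\step}[2]{\par\medskip\noindent{\em #1 step.} #2.\par\smallskip\noindent}

\title{On the universal torsors of cubic surfaces\\ with a Brauer class of order three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider smooth cubic surfaces $S$ over a field $K$ of characteristic zero that have a Galois invariant triplet of pairs of Steiner trihedra. These include all those for which $\Br(S)/\Br(K)$ has an element of order three. We show that every universal torsor over $S$ having a rational point is stably rational. Over a number field, it follows that there are only finitely many $R$-equivalence classes. We also prove that, if $S$ has a rational point, the Brauer-Manin obstruction is the only obstruction to weak approximation.
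\end{abstract}

\section{Introduction}

\begin{ttt}
A smooth cubic surface $S$ over a number field $K$ that has one rational point has a Zariski dense set of them. Nevertheless, weak approximation may fail, as Swinnerton-Dyer~\cite{SD1} discovered in 1962. Manin~\cite{Ma} accounted for such failures by means of the Brauer group. He also introduced $R$-equivalence, the relation generated by joining points with rational curves defined over~$K$.

Two problems go back to this work. Is $S(K)$ dense in the Brauer-Manin set $S(\mathbb A_K)^{\Br}$, as conjectured by Colliot-Th\'el\`ene and Sansuc? And is the set $S(K)/R$ finite?
\end{ttt}

\begin{ttt}
Colliot-Th\'el\`ene and Sansuc~\cite{CS2} reduced both problems, for any geometrically rational surface, to questions on its universal torsors. The first question is whether a universal torsor having a rational point is rational, or at least stably rational~\cite[\S2.8]{CS2}. The second is whether universal torsors satisfy the Hasse principle.
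\end{ttt}

\begin{ttt}
For Ch\^atelet surfaces, both questions were answered positively in~\cite{CSS}. For quartic del Pezzo surfaces with a rational point, density in the Brauer-Manin set is due to Salberger and Skorobogatov~\cite{SaS}. The rationality of the torsors in degree four was proven only recently, by Tschinkel and Zhang~\cite{TZ}. On the other hand, Scavia, Tschinkel, and Zhang~\cite{STZ} found del Pezzo surfaces of degrees one and two with universal torsors that have a rational point and are not stably rational.

This leaves degree three. The results on quartic surfaces apply to cubic surfaces containing a rational line, but not to those of Picard rank one. For the latter, approximation is known away from a finite set of places~\cite{SD3}, and there are results on $R$-equivalence over local fields, cf.~\cite{KSH}. In this article, we solve the two problems for all cubic surfaces having a rational point and a non-constant Brauer class of order three.
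\end{ttt}

\begin{ttt}
A pair of Steiner trihedra on $S_\Kb$ contains nine of the 27 lines. A {\em triplet\/} is an ordered triple of such pairs that together contain all the lines. Thus, it is Galois invariant when each of the three pairs is.

Suppose that $\Br(S)/\Br(K)$ has an element of order three. Then the group $H^1(K,\Pic(S_\Kb))$ is $\mathbb Z/3\mathbb Z$ or $(\mathbb Z/3\mathbb Z)^2$, by~\cite{SD2}. Elsenhans and Jahnel showed that this forces the existence of a Galois invariant triplet~\cite[Proposition~3.15]{EJ}. Their proof is an inspection of the subgroups of $W(E_6)$ and therefore valid over any base field. We will work under this weaker assumption.
\end{ttt}

\begin{theo}\label{A}
Let $K$ be a field of characteristic zero and $S$ a smooth cubic surface over $K$ having a Galois invariant triplet.

\smallskip\noindent
{\rm a)} If $\cT$ is a universal torsor over $S$ such that $\cT(K)\neq\emptyset$, then $\cT\times\bA^6$ is $K$-rational.

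\smallskip\noindent
{\rm b)} For $o\in S(K)$, the map $x\mapsto[x]-[o]$ is a bijection from $S(K)/R$ to the Chow group $A_0(S)$ of zero-cycles of degree zero.

\smallskip\noindent
{\rm c)} If $K$ is finitely generated over $\mathbb Q$, then $S(K)/R$ is finite.
\end{theo}

\begin{theo}\label{B}
Let $K$ be a number field and $S$ a smooth cubic surface over $K$ having a Galois invariant triplet and a rational point. Then the universal torsors over $S$ satisfy the Hasse principle and weak approximation, and $S(K)$ is dense in $S(\mathbb A_K)^{\Br}$.
\end{theo}

\begin{rem}[Scope of the results]
The existence of an invariant triplet restricts only the Galois operation on the lines. The surface $S_\Kb$ may be any smooth cubic surface. Both theorems are unconditional. We do not prove that $\cT$ itself is rational, nor that $S(\mathbb A_K)^{\Br}\neq\emptyset$ implies $S(K)\neq\emptyset$.
\end{rem}

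\begin{ttt}
Our approach is to replace the torsor by a variety having a simpler geometry. The triplet arranges the 27 lines into three $3\times3$ matrices. The sum of the corresponding line bundles carries Cartan's cubic form, and its sections of rank one form a variety $Z\subset\bP^{26}$ of dimension eleven. In section~\ref{secZ}, we show that two general points of $Z$ are joined by a canonical conic, which makes $Z$ rational. In section~\ref{secT}, we show that $Z$ is stably birational to the torsor. This is where the triplet is essential. In section~\ref{secH}, the quadrics of the Cayley plane are used to cut $Z$ into del Pezzo threefolds, to which the fibration method applies. This yields zero-cycles, which are turned into points in the final section.
\end{ttt}

\begin{rem}[Related constructions]
The $E_6$-bundle given by the 27 lines was studied by Friedman and Morgan~\cite{FM}. Serganova and Skorobogatov~\cite{SeS} embedded universal torsors into the cone over the Cayley plane. Obtaining rationality from the projective geometry of two general points is the strategy of~\cite{TZ}, where secant lines of the torsor itself are used. The argument with conics in~\ref{rat} is known from the theory of conic-connected manifolds~\cite{IR}. The exceptional collection in~\ref{res} is one of the three-block collections of Karpov and Nogin~\cite{KN}.
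\end{rem}

\section{Triplets and torsors -- Generalities}

\begin{ttt}
Throughout, $K$ is a field of characteristic zero and $S$ is a smooth cubic surface over $K$ with a Galois invariant triplet. We write $H$ for the class of a plane section and $\sim$ for $K$-birational equivalence. Loci defined by equations are given their reduced structure.
\end{ttt}

\paragraph{\em The N\'eron-Severi torus.}

\begin{nota}
The group $W(E_6)$ is transitive on triplets, the stabilizer being of order 216~\cite[Remarks~3.4]{EJ}. We may therefore suppose that, in Schl\"afli's notation, the three sets of nine lines are $\{\lambda_{ij}\}$, $\{\mu_{jk}\}$, and $\{\nu_{ki}\}$, where
$$(\lambda_{i1},\lambda_{i2},\lambda_{i3})=(a_i,b_i,c_{i'i''}),\quad
(\mu_{1k},\mu_{2k},\mu_{3k})=(b_k,a_k,c_{k'k''}),\quad \nu_{ki}=c_{ik}$$
for $\{i,i',i''\}=\{1,2,3\}$ and $\{k,k',k''\}=\{4,5,6\}$. Two lines of the same set meet if and only if both their indices differ. Two lines of different sets meet if and only if they agree in the index ($i$, $j$, or $k$) that the sets have in common. Hence, the stabilizer is the group $S_3\times S_3\times S_3$ permuting $i$, $j$, and $k$. The Galois operation on the three index sets defines cubic \'etale $K$-algebras $E_A$, $E_B$, and~$E_C$.

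Let $h,e_1,\ldots,e_6$ be the usual basis of $\Pic(S_\Kb)$ and put
\begin{gather*}
A_i=-e_i,\qquad C_k=2h-e_1-\cdots-e_6+e_k,\\
B_1=0,\qquad B_2=2h-e_1-\cdots-e_6,\qquad B_3=h-e_1-e_2-e_3.
\end{gather*}
Then $B_j-A_i=\lambda_{ij}$, $C_k-B_j=\mu_{jk}$, and $A_i+H-C_k=\nu_{ki}$. Further,
\begin{equation}\label{rel}
\textstyle\sum B_j-\sum A_i=H=\sum C_k-\sum B_j .
\end{equation}
The difference of two distinct classes denoted by the same letter is a root.
\end{nota}

\begin{ttt}
The formal combinations of the nine symbols $A_i,B_j,C_k$ with coefficient sum zero form a lattice of rank eight. It maps equivariantly onto $\Pic(S_\Kb)$, and the kernel is generated by the relation~\eqref{rel}. Thus, the N\'eron-Severi torus is $T=\widetilde T/\Gm$ for
$$\widetilde T=\{(a,b,c)\in E_A^*\times E_B^*\times E_C^*\mid \Nm(a)\Nm(c)=\Nm(b)^2\}.$$
Here, the unit groups are considered as $K$-tori and $\Gm$ is embedded diagonally.

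We fix a universal torsor $\cT\to S$. This is a $T$-torsor such that the functions of weight $\chi\in\Pic(S_\Kb)$ are the sections of a line bundle of class~$\chi$. It has dimension nine. Recall from \cite[\S2.1]{CS2} that the units on $\cT_\Kb$ are constant and that the Brauer group of a smooth compactification of $\cT$ consists of constant classes.
\end{ttt}

\begin{ttt}\label{bundles}
On $S_\Kb$, put $\cA=\bigoplus\cO(A_i)$, $\cB=\bigoplus\cO(B_j)$, and $\cC=\bigoplus\cO(C_k)$. These bundles need not descend to~$K$. However, they are associated with the representations $E_A$, $E_B$, and $E_C$ of $\widetilde T$, twisted by one and the same character. Hence, $\cT$ provides $K$-structures on all the bundles of homomorphisms between them. These are compatible with composition. For example, a homomorphism $M\colon\cB\to\cC$ is the same as a function
$$M\colon\cT\to\Hom_K(E_B,E_C)\quad\text{such that}\quad M((a,b,c)y)=c\,M(y)\,b^{-1}.$$
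The endomorphism algebras of $\cA$, $\cB$, and $\cC$ are $E_A$, $E_B$, and $E_C$.

In the same way, $\cH=\det\cB\otimes(\det\cA)^{-1}$ is a line bundle of class $H$ on~$S$. By~\eqref{rel}, there is a $K$-isomorphism
$$\iota\colon\det\cC\otimes(\det\cB)^{-1}\longrightarrow\cH .$$
It is unique up to a scalar, which is arbitrary for the moment and will be fixed in~\ref{Phi}. Finally, we put
$$\cV=\mathcal Hom(\cA,\cB)\oplus\mathcal Hom(\cB,\cC)\oplus\mathcal Hom(\cC,\cA\otimes\cH)$$
and $V=H^0(S,\cV)=V_1\oplus V_2\oplus V_3$. Over $\Kb$, we have $\cV=\bigoplus_\ell\cO(\ell)$, the sum running over the 27 lines. We choose non-zero sections $s_\ell$ of the summands and write the elements of $V_\Kb$ as $z=\sum z_\ell s_\ell$.
\end{ttt}

\paragraph{\em Cartan's cubic form.}

\begin{ttt}
On the space $J$ of triples of $3\times3$ matrices, consider the form
$$N(M_1,M_2,M_3)=\det M_1+\det M_2+\det M_3-\tr(M_3M_2M_1).$$
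Its differential at $u\in J$ is denoted by $u^\#\in J^\vee$. Writing $M^\#$ for the adjugate of a matrix and using the trace pairing, one has
\begin{equation}\label{sharp}
(M_1,M_2,M_3)^\#=(M_1^\#-M_3M_2,\;M_2^\#-M_1M_3,\;M_3^\#-M_2M_1).
\end{equation}
Put $u\times v=(u+v)^\#-u^\#-v^\#$. Then $\langle u\times v,w\rangle$ is symmetric in $u,v,w$. A non-zero element $u$ is said to be of {\em rank one\/} if $u^\#=0$.
\end{ttt}

\begin{facts}\label{facts}
Over an algebraically closed field, the following is classical. See \cite{SV} and \cite{IM} for the Cayley plane and \cite{Ig} and \cite{Ku} for the spinors.

\smallskip\noindent
i) The stabilizer of $N$ is a connected group of type $E_6$, and the 27 matrix entries are weight coordinates. The elements of rank one form the {\em Cayley plane\/} $\bO\subset\bP(J)$. It is homogeneous, of dimension 16, and has canonical bundle $\cO(-12)$. Similarly, there is the dual Cayley plane $\bO^\vee\subset\bP(J^\vee)$.

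\smallskip\noindent
ii) Each of the 27 coordinates determines a decomposition $J=J_1\oplus J_{16}\oplus J_{10}$. Here, $J_{10}$ corresponds to the coordinates that occur together with the given one in a monomial of~$N$. The summands are the trivial, a half-spin, and the vector representation of $\mathrm{Spin}_{10}$. There is an equivariant quadratic map $\gamma\colon J_{16}\to J_{10}$ such that, for $c\ne0$, the element $(c,u,r)$ is of rank one if and only if $cr=\gamma(u)$. Thus, $J_{16}$ is an affine chart of~$\bO$. Its translations are induced by elements of~$E_6$.

\smallskip\noindent
iii) The zero locus $\Sigma$ of $\gamma$ is the cone of {\em pure spinors}. It is factorial, of dimension eleven, and spans $J_{16}$. The variety $\bP(\Sigma)$ is smooth with canonical bundle $\cO(-8)$. Its projective dual is the variety of pure spinors in $J_{16}^\vee$. The vectors in $J_{10}$ that annihilate a non-zero spinor under Clifford multiplication form a space of dimension five if the spinor is pure, and of dimension one otherwise.

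\smallskip\noindent
iv) Every $[\xi]\in\bO^\vee$ determines a subspace $J_\xi\subset J$ of dimension ten, on which $u^\#=q(u)\xi$ for a non-degenerate quadratic form~$q$. Thus, $Q_\xi=\bP(J_\xi)\cap\bO$ is a smooth quadric of dimension eight. If $u,v$ are of rank one and $\xi=u\times v\neq0$, then $[\xi]\in\bO^\vee$ and $u,v$ is a hyperbolic pair in~$J_\xi$. Its orthogonal complement in $J_\xi$ is $\{w\in J\mid u\times w=v\times w=0\}$.

\smallskip\noindent
v) The points $[\xi]$ such that $Q_\xi$ passes through a given point of $\bO$ form a smooth quadric of dimension eight. For the origin of the chart in ii), these $Q_\xi$ meet the chart in the subspaces $\{u\in J_{16}\mid n\cdot u=0\}$, for $n\in J_{10}$ non-zero and isotropic. The annihilator of this subspace is $\{\varphi\in J_{16}^\vee\mid n\cdot\varphi=0\}$.
\end{facts}

\section{The variety of rank one sections}\label{secZ}

\begin{defi}
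By means of $\iota$, the formula for $N$ defines a cubic form $\cV\to\cH$. Locally on $S_\Kb$, it is isomorphic to Cartan's form. Its 45 monomials correspond to the tritangent planes. We put
$$\widehat Z=\{z\in V\mid z^\#=0\}$$
and let $Z\subset\bP(V)$ be the associated projective $K$-variety. Here, $z^\#$ is a section of $\cV^\vee\otimes\cH$. In particular, $Z$ is an intersection of quadrics.

The torus $T$ operates on $\cO(\ell)$ by the character~$\ell$. This multiplies $N$ by the character $H$ and, therefore, preserves~$Z$. The 27 points $[s_\ell]\in Z(\Kb)$ will be called the {\em vertices}. Up to Corollary~\ref{rat}, we work over~$\Kb$.
\end{defi}

\paragraph{\em Local structure.}

\begin{prop}\label{charts}
{\rm a)} For every line $m$, the coordinates $z_\ell/z_m$, for $\ell$ skew to $m$, identify $Z_m=Z\cap\{z_m\neq0\}$ with a cone in $\bA^{16}$ that is linearly isomorphic to~$\Sigma$.

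\smallskip\noindent
{\rm b)} $Z$ is irreducible of dimension eleven and smooth away from the vertices.

\smallskip\noindent
{\rm c)} The canonical bundle of the smooth locus is $\cO(-6)$.
\end{prop}

\begin{proof}
a) Write $\cV=\cO(m)\oplus\cV_{16}\oplus\cV_{10}$, where the last two summands collect the lines skew to $m$ and those meeting~$m$. Fact~\ref{facts}.ii) yields a quadratic map $\gamma\colon\cV_{16}\to\cV_{10}(m)$. A section $(s_m,u,r)$ lies in $\widehat Z$ if and only if $s_mr=\gamma(u)$. For given $u$, there is at most one such~$r$, and there is one exactly when $\gamma(u)$ vanishes along~$m$.

The restriction of $\cV_{10}(m)$ to $m$ is a sum of line bundles of degree zero and, hence, trivial. It therefore suffices that $\gamma(u)$ vanishes at one fixed point $p\in m$, i.e., that $u(p)$ is a pure spinor or zero. As no line skew to $m$ contains $p$, evaluation $H^0(\cV_{16})\to\cV_{16}(p)$ is bijective. This proves~a).

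\smallskip\noindent
b) The charts $Z_m$ are irreducible and cover~$Z$. If $m$ and $m'$ are skew, then $Z_m\cap Z_{m'}\neq\emptyset$ by~a). Any two lines are connected by a chain in which consecutive lines are skew. The assertion follows.

\smallskip\noindent
c) By Fact~\ref{facts}.iii), the smooth locus of $\Sigma$ has a nowhere vanishing form of top degree that is $\mathrm{Spin}_{10}$-invariant and homogeneous of degree eight. Let $\omega_m$ be the corresponding form on~$Z_m$. The torus $T$ operates on $\bA^{16}$ through $\Gm\cdot\mathrm{Spin}_{10}$. Hence, the weight of $\omega_m$ is half the sum of the weights $\ell-m$ of the sixteen coordinates.

The sum of all lines is $9H$, and that of the ten lines meeting $m$ is $5(H-m)$. Thus, the lines skew to $m$ add up to $4H+4m$ and $\omega_m$ has weight $2H-6m$. Consequently, all the $z_m^6\omega_m$ have the same weight. For $m'$ skew to $m$, the function $z_{m'}/z_m$ is a prime element in the factorial ring of~$Z_m$, being homogeneous of degree one. Up to constants, the units on $Z_m\cap Z_{m'}$ are its powers. Hence, $z_m^6\omega_m$ and $z_{m'}^6\omega_{m'}$ differ by a constant factor. It follows that $z_m^6\omega_m$ trivializes the canonical bundle twisted by $\cO(6)$.
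\end{proof}

\paragraph{\em The conic through two points.}

\begin{prop}\label{conic}
Let $(z,z')$ be a general point of $\widehat Z\times\widehat Z$. Then $\xi=z\times z'$ vanishes nowhere on $S$ and
$$W=\{w\in V\mid z\times w=z'\times w=0\}$$
is of dimension one. Further,
$$U_\xi=\{u\in V\mid u(x)\in J_{\xi(x)}\text{ for all }x\in S\}$$
is equal to $\langle z,z'\rangle\oplus W$. On this space, $u^\#=q(u)\xi$ for a non-degenerate quadratic form~$q$. In particular, $\bP(U_\xi)\cap Z$ is a smooth conic through $[z]$ and~$[z']$.
\end{prop}

\begin{proof}
\step{First}{The linear map $\xi\colon V\to H^0(S,\cH)$ is surjective}
This is an open condition on $(z,z')$, so one example suffices. As $Z$ is irreducible and contains the vertices, there is some $z\in\widehat Z$ with no coordinate equal to zero. Take $z'=s_m+s_{m'}$ for two skew lines $m,m'$. This is a point of $\widehat Z$, since no tritangent plane contains both lines.

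Each of the five tritangent planes through $m$ contains exactly one line $\ell\neq m$ that is skew to~$m'$. Then $\langle\xi,s_\ell\rangle$ is a non-zero linear form defining that plane. Hence, the image contains all linear forms vanishing on~$m$. The same is true for $m'$, and these forms together span $H^0(S,\cH)$.

In particular, $\xi$ vanishes nowhere on~$S$.

\step{Second}{The quadratic space}
The tangent space $T_z\widehat Z$ is contained in $\{w\mid z\times w=0\}$ and, therefore, in $\ker\xi$. The same holds for~$z'$. We have two subspaces of dimension twelve in a space of dimension $27-4=23$. Their intersection lies in $W$, whence $W\neq0$.

For $u\in U_\xi$, Fact~\ref{facts}.iv) shows that $u^\#=q(u)\xi$ for a regular function $q(u)$ on~$S$. This function is constant. Thus, $q$ is a quadratic form on $U_\xi$, the isotropic vectors of which are the elements of $U_\xi\cap\widehat Z$. By the same fact, $z,z'$ is a hyperbolic pair with orthogonal complement~$W$.

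\step{Third}{$W$ has no non-zero isotropic vector}
If $w$ were one, then the lines from $[w]$ to $[z]$ and to $[z']$ would lie in~$Z$. We show that two general points are not joined by two lines.

If $[z]$ is joined to a vertex $[s_m]$ by a line in $Z$, then $s_m\times z=0$. This forces $z_\ell=0$ for the lines $\ell$ meeting~$m$. Hence, the lines through a general point lie in the smooth locus. As the characteristic is zero, they are free~\cite[II.3]{Ko}. By Proposition~\ref{charts}, the free lines in the smooth locus form a family of dimension $6+11-3=14$. The evaluation map from the universal line to $Z$ is smooth of relative dimension four.

Thus, the lines through $[z]$ sweep out a set of dimension at most five. The free lines meeting this set form a family of dimension at most nine. They sweep out a set of dimension at most ten, which does not contain the general point~$[z']$.

As the base field is algebraically closed, we conclude that $\dim W=1$ and that $q$ is non-degenerate.
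\end{proof}

\begin{coro}\label{rat}
If $Z(K)$ is Zariski dense in $Z$, then $Z$ is $K$-rational.
\end{coro}

\begin{proof}
Choose a smooth point $z\in\widehat Z(K)$ such that Proposition~\ref{conic} applies to $(z,z')$ for general~$z'$. Sending $[z']$ to the tangent direction of the conic at $[z]$ defines a rational map
$$\varphi\colon Z\dashrightarrow\bP(T_z\widehat Z/\langle z\rangle)\cong\bP^{10}$$
over~$K$. The tangent line is spanned by $z$ and~$W$. For every $w$ in this span that is not a multiple of $z$, the section $w^\#$ is a non-zero multiple of~$\xi$. Hence, $\varphi([z'])$ determines $U_\xi$ and the conic. Conversely, for every point $[z'']\neq[z]$ of the conic, $z\times z''$ is a non-zero multiple of $\xi$, so $z''$ leads to the same conic.

Thus, the general fibres of $\varphi$ are open subsets of the conics. For reasons of dimension, $\varphi$ is dominant. Its generic fibre is birational to a smooth conic having the rational point~$[z]$. Hence, $Z\sim\bP^{10}\times\bP^1$.
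\end{proof}

\section{Comparison with the torsor}\label{secT}

\begin{ttt}
The link between $\cT$ and $Z$ is the $K$-variety
$$Y=\{(M_1,M_2)\in V_1\oplus V_2\mid\det M_1=\det M_2\text{ defines a smooth curve on }S\}.$$
For a geometric point of $Y$, this curve $\Gamma$ is a plane section and, hence, of genus one. As $\Gamma$ is smooth, $L_1=\coker M_1$ and $L_2=\coker M_2$ are line bundles on~$\Gamma$. We will see that their degrees differ by one, so that their quotient defines a point of~$S$. To go back from the point to the matrices, we resolve its structure sheaf.
\end{ttt}

\paragraph{\em The resolution of a point.}

\begin{ttt}
A line bundle on $S_\Kb$ has no cohomology if its class is a root, the negative of a line, or the negative of a conic. Hence, the nine line bundles $\cO(A_i),\cO(B_j),\cO(C_k)$, in this order, form an exceptional collection, and those belonging to the same letter are mutually orthogonal. On a del Pezzo surface, every exceptional collection is part of a full one~\cite{KO}. As $K_0(S_\Kb)$ has rank nine, ours is full. Observe that $\Hom(\cO(A_i),\cO(C_k))$ is of dimension two and defines a pencil of conics without base points.

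Let $y\in\cT(\Kb)$ lie over $x\in S(\Kb)$. It identifies the fibre $\cC(x)$ with $E_C\otimes\Kb$. The trace then defines a surjection
$$\varepsilon_y\colon\cC\to\cO_x$$
onto the skyscraper sheaf, which is non-zero on each of the three summands. Since $\widetilde T\to E_C^*$ is surjective, every map of this kind is proportional to some~$\varepsilon_y$.
\end{ttt}

\begin{lem}\label{res}
Put $\cK=\ker\varepsilon_y$. Then $R_j=\Hom(\cO(B_j),\cK)$ is of dimension two, and the evaluation map is part of an exact sequence
$$\textstyle 0\to\cA\to\bigoplus_j\cO(B_j)\otimes R_j\to\cC\to\cO_x\to0 .$$
This sequence remains exact when $\Hom(\cA,\,.\,)$ is applied.
\end{lem}

\begin{proof}
By the property of $\varepsilon_y$ just noticed, $\RHom(\cO(C_k),\cK)=0$. For fixed $j$, the three lines $\mu_{jk}$ are skew. Hence, $\Hom(\cO(B_j),\cC)\to\Hom(\cO(B_j),\cO_x)$ is surjective and $\RHom(\cO(B_j),\cK)=R_j$ is of dimension two. Likewise, $\RHom(\cO(A_i),\cK)$ is concentrated in degree zero and of dimension five.

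The cone of $\bigoplus\cO(B_j)\otimes R_j\to\cK$ is right orthogonal to $\cB$ and~$\cC$. By fullness, it is a direct sum of shifts of the~$\cO(A_i)$. Thus, kernel and cokernel of this map are sums of the~$\cO(A_i)$. The cokernel vanishes, since $\Hom(\cK,\cA)=\Hom(\cC,\cA)=0$. As $\mathrm{Ext}^1(\cA,\cA)=0$, the functor $\Hom(\cO(A_i),\,.\,)$ preserves exactness. It shows that $\cO(A_i)$ occurs in the kernel $6-5=1$ times.
\end{proof}

\begin{cons}[of a morphism to $Y$]\label{Phi}
i) The space $V_2$ is a free $E_B$-module of rank three. The spaces $V_1\oplus V_1$ and $\Hom(\cA,\cC)$ are free $E_A$-modules of rank six. On each of these three modules, we fix a determinant form, defined over~$K$. All three are denoted by $|\ldots|$.

Composition with $\varepsilon_y$, i.e.\ $M\mapsto\tr\circ M(y)$, defines surjective linear maps $V_2\to E_B$ and $\Hom(\cA,\cC)\to E_A$. Here, an \'etale algebra is identified with its dual. We call these maps $\varepsilon_y$, too. They depend algebraically on $y\in\cT$, over~$K$.

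\smallskip\noindent
ii) The kernels $R_y\subset V_2$ form a vector bundle of rank six on~$\cT$. Let $\cR$ be the open subset of its total space formed by the pairs $(y,M_2)$ such that $\det M_2$ defines a smooth curve.

This set is non-empty. Indeed, consider the matrices $M_2$ supported on two of the three even permutations. Their determinants form a pencil, spanned by two tritangent planes having no line of $S$ in common. A general member of the pencil cuts out a smooth curve. For a general point $x$ of that curve, $\cC\to\coker M_2\to\cO_x$ is non-zero on each summand, as $\Hom(\cC,\cB)=0$. So it is proportional to some~$\varepsilon_y$. Therefore,
\begin{equation}\label{RT}
\cR\sim\cT\times\bA^6 .
\end{equation}

\noindent
iii) Let $\mathcal F$ be the variety of all $(y,M_2,M_2')$ such that $M_2,M_2'\in R_y$ and
$$|M_2,M_2',M|=\varepsilon_y(M)\quad\text{for all }M\in V_2 .$$
Geometrically, this is an $\mathrm{SL}_2^3$-torsor over~$\cT$. For a point of $\mathcal F$, define
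$$\psi\colon V_1\oplus V_1\to\Hom(\cA,\cC),\qquad(P,P')\mapsto M_2'P-M_2P' .$$
By Lemma~\ref{res}, the image of $\psi$ is $\ker\varepsilon_y$. Cramer's rule singles out a generator $v=(M_1,M_1')$ of $\ker\psi$, characterized by
\begin{equation}\label{cramer}
|v,v_1,\ldots,v_5|\,\varepsilon_y(u)=|\psi v_1,\ldots,\psi v_5,u|\quad\text{for all }v_1,\ldots,v_5,u .
\end{equation}
This defines a $K$-morphism $\mathcal F\to V_1\oplus V_1$. The resolution takes the form
\begin{equation}\label{seq}
0\to\cA\xrightarrow{(M_1,M_1')}\cB\oplus\cB\xrightarrow{(M_2',-M_2)}\cC\to\cO_x\to0 .
\end{equation}

\noindent
iv) Outside a subset of codimension two in $S\times\mathcal F$, this is a short exact sequence of vector bundles. Its determinant is an isomorphism between $\det\cC\otimes(\det\cB)^{-1}$ and $\cH$ on $S\times\mathcal F$. With the appropriate sign, it takes the minor $\det M_2$ to the complementary minor $\det M_1$. As the units on $\mathcal F$ are constant, this isomorphism is independent of the point of~$\mathcal F$. {\em From now on, we take it as $\iota$.} Then $\det M_1=\det M_2$.

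\smallskip\noindent
v) Every point of $\cR$ may be completed to a point of~$\mathcal F$. The element $M_2'$ is unique up to adding $M_2t$ for $t\in E_B$, which does not change~$M_1$. We obtain a $K$-morphism
$$\Phi\colon\cR\to Y,\qquad(y,M_2)\mapsto(M_1,M_2).$$
The snake lemma, applied to~\eqref{seq}, yields an exact sequence
\begin{equation}\label{LL}
0\to L_1\to L_2\to\cO_x\to0 .
\end{equation}
\end{cons}

\begin{prop}\label{TY}
The variety $Y$ is geometrically irreducible of dimension $14$, and $\cT\times\bA^6\sim Y\times\bA^1$.
\end{prop}

\begin{proof}
The subgroup $\Gm=\{(t^2,t,1)\}\subset T$ operates freely on $\cR$, by moving $y$ and fixing~$M_2$. We claim that $\Phi$ is surjective on geometric points and that its fibres are the orbits. In characteristic zero, this implies that $\cR/\Gm\to Y$ is birational. Hilbert's Theorem~90 and \eqref{RT} then give the assertion. Let $(M_1,M_2)\in Y(\Kb)$.

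\step{First}{The point $x$}
We have $\chi(L_1(-B_j))=1-0$ and $\chi(L_2(-B_j))=3-1$. Thus, these two line bundles on $\Gamma$ are of degrees one and two. There is a unique $x\in\Gamma$ such that $L_2\cong L_1(x)$.

The composition $\varepsilon\colon\cC\to L_2\to\cO_x$ is non-zero on each summand. Otherwise, the non-zero map $\cO(C_k)\to L_2$ would factor through~$L_1$. But $\Hom(\cC,L_1)=0$, since $L_1$ is resolved by $\cA$ and~$\cB$.

By \eqref{LL}, a preimage of $(M_1,M_2)$ is necessarily of the form $(y,M_2)$, where $y$ lies over $x$ and $\varepsilon_y$ is proportional to~$\varepsilon$. The points $y$ fulfilling these two conditions form a principal homogeneous space under the five-dimensional torus
$$T'=\{(a,b,1)\mid\Nm(a)=\Nm(b)^2\}\subset T .$$
For each of them, $\Phi(y,M_2)=(M_1^y,M_2)$, where $M_1^y$ has the same determinant as $M_1$ and an isomorphic cokernel.

\step{Second}{The matrices having given determinant and cokernel}
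The space $\Hom(\cO(B_j),L_1)$ is of dimension one, and the $j$-th component of $\cB\to L_1$ is non-zero. Hence, $L_1$ determines $M_1$ up to $M_1\mapsto bM_1a^{-1}$. If a pair $(a,b)$ fixes $M_1$, then it induces a scalar on $L_1$, and both $a$ and $b$ are equal to this scalar. Consequently, the matrices in question form a principal homogeneous space under the four-dimensional torus
$$T''=\{(a,b)\in E_A^*\times E_B^*\mid\Nm(a)=\Nm(b)\}/\Gm .$$

\step{Third}{Dependence on $y$}
Replace $y$ by $(a,b,1)y$. Then $\varepsilon_y$ is multiplied by $b^{-1}$ on $V_2$ and by $a^{-1}$ on $\Hom(\cA,\cC)$. Thus, $M_2'$ may be replaced by $M_2'b^{-1}$. This changes $\psi$ into $\psi\circ g$ for $g(P,P')=(b^{-1}P,P')$. The determinant of $g$ over $E_A$ is $\Nm(b)^{-1}$. By~\eqref{cramer}, $v$ is replaced by $a\det(g)\,g^{-1}v$. In other words,
$$M_1^{(a,b,1)y}=\Nm(b)^{-1}\,b\,M_1^y\,a .$$
Hence, $y\mapsto M_1^y$ is equivariant with respect to a homomorphism $T'\to T''$. By the second step, $(a,b,1)$ is in the kernel exactly when $a$ and $b$ are scalars and $a=b^2$. For reasons of dimension, $T'\to T''$ is surjective. This proves the claim.
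\end{proof}

\paragraph{\em The third matrix.}

\begin{prop}\label{YZ}
One has $Y\times\bA^1\sim\widehat Z\times\bA^3$.
\end{prop}

\begin{proof}
For a geometric point $(M_1,M_2)$ of $Y$, let us call $\kappa=(\kappa_1,\kappa_2,\kappa_3)\in E_B\otimes\Kb$ a {\em relation\/} if
$$M_1^\#\kappa M_2^\#\colon\cC\to\cA\otimes\cH^2$$
vanishes along~$\Gamma$.

\step{First}{The relations form a space of dimension one}
Along $\Gamma$, the adjugates factor as
$$\cB\twoheadrightarrow L_1\hookrightarrow\cA(H)|_\Gamma\quad\text{and}\quad
\cC\twoheadrightarrow L_2\hookrightarrow\cB(H)|_\Gamma .$$
The component $\cO(B_j)|_\Gamma\to L_1$ is non-zero. So is $L_2\to\cO(B_j+H)|_\Gamma$. Otherwise, a row of $M_2^\#$ would be divisible by $\det M_2$, and the quotient would be a non-zero map $\cC\to\cO(B_j)$. Both components are sections of line bundles of degree one. Let $p_j$ and $q_j$ be their zeroes.

Their product $\sigma_j$ is a section of the line bundle $L_1\otimes L_2^{-1}(H)$ of degree two, and $\kappa$ is a relation if and only if $\sum\kappa_j\sigma_j=0$. For a root $\alpha$, we have $H^0(S,\cO(\alpha))=0$ and $H^1(S,\cO(\alpha-H))=H^1(S,\cO(-\alpha))^\vee=0$. Hence, $\cO(\alpha)|_\Gamma$ is non-trivial. This shows that $p_1,p_2,p_3$ are distinct. The three divisors $p_j+q_j$ therefore cannot all coincide, and the $\sigma_j$ span the whole two-dimensional space of sections.

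\step{Second}{At a general point of $Y$, the non-zero relations are invertible}
If one component of a non-zero relation vanishes, then $p_j+q_j=p_{j'}+q_{j'}$ for the two other indices. Hence $p_j=q_{j'}$, which means that
$$L_1\otimes L_2\cong\cO(B_j+B_{j'}+H)|_\Gamma .$$
This is a proper closed condition on the irreducible five-dimensional variety of all triples $(\Gamma,L_1,L_2)$ having the given degrees. On the other hand, as in the second step of~\ref{TY}, a triple determines each of the two matrices up to a torus of dimension five. Equality of the determinants imposes one condition. Thus, the image of $Y$ in the variety of triples is of dimension $14-9=5$ and, hence, dense.

\step{Third}{Conclusion}
Let $Y'$ be the $K$-variety of all $(M_1,M_2,\kappa)$ such that $\kappa$ is an invertible relation. It is dense and open in a line bundle over $Y$, so $Y'\sim Y\times\bA^1$.

Let $\widehat Z^\circ\subset\widehat Z$ be the open subset where $\det M_1$ defines a smooth curve. By~\eqref{sharp}, a section $(M_1,M_2,M_3)$ such that $\det M_1\neq0$ belongs to $\widehat Z$ if and only if
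$$\det M_1=\det M_2\quad\text{and}\quad M_3=M_1^\#M_2^\#/\det M_1 .$$
Thus, $\widehat Z^\circ$ is isomorphic to the locus in $Y$ where $1$ is a relation. It follows that
$$\widehat Z^\circ\times E_B^*\to Y',\qquad
((M_1,M_2,M_3),t)\mapsto\big(\Nm(t)^{-1}t^2M_1,\;M_2t^{-1},\;t\big)$$
is an isomorphism. Indeed, both determinants get multiplied by $\Nm(t)^{-1}$. The new adjugates are, up to scalars, $M_1^\#t^{-2}$ and $tM_2^\#$. In particular, $\widehat Z^\circ$ is non-empty and, therefore, dense in~$\widehat Z$.
\end{proof}

\begin{coro}\label{TZ}
For every universal torsor, $\cT\times\bA^6\sim Z\times\bA^4$.\qed
\end{coro}

\begin{ttt}{\bf Proof of Theorem~\ref{A}.a).}
Let $x\in S(K)$ be the image of a point of $\cT(K)$. The $R$-equivalence class of $x$ is Zariski dense in $S$ \cite[Proposition~2.1]{CT}. Over every point of this class, the fibre of $\cT$ is a trivial torsor \cite[Proposition~2.7.2]{CS2}. As $T(K)$ is Zariski dense in $T$, we see that $\cT(K)$ is Zariski dense in~$\cT$. By Corollary~\ref{TZ}, $Z(K)$ is Zariski dense in~$Z$. Corollary~\ref{rat} shows that $Z$ is $K$-rational. Hence, so is $\cT\times\bA^6$.\qed
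\end{ttt}

\section{Zero-cycles on the torsor}\label{secH}

\paragraph{\em A family of del Pezzo threefolds.}

\begin{ttt}
Suppose that $S(K)\neq\emptyset$. We no longer assume that $\cT$ has a rational point. Choose $o\in S(K)$ on none of the lines. Evaluation at $o$ identifies $V$ with the fibre $\cV(o)$, which carries a $K$-form of Cartan's cubic. We obtain $K$-forms of $\bO$ and $\bO^\vee$, denoted by the same letters, and an inclusion $Z\subset\bO$. For $b=[\xi]\in\bO^\vee$, we put $Z_b=Z\cap Q_\xi$. These are the fibres of
$$I=\{(z,b)\in Z\times\bO^\vee\mid z\in Z_b\}\longrightarrow\bO^\vee .$$
\end{ttt}

\begin{prop}\label{dP}
For general $b$, the variety $Z_b$ is a smooth, geometrically connected threefold of degree at least five with canonical bundle $\cO(-2)$.
\end{prop}

\begin{proof}
We work over $\Kb$.

\step{First}{The general $Z_b$ is non-empty}
It suffices to find one $Q_\xi$ meeting $Z$ transversally at one smooth point. Consider the chart $J_{16}$ of $\bO$ belonging to a line~$m$. By Proposition~\ref{charts}, $Z$ meets it in a cone $\Sigma'$ that is linearly isomorphic to~$\Sigma$. We have $\Sigma'\neq\Sigma$. Otherwise, the ten coordinates $r=\gamma(u)$ would vanish on the whole of $Z$, which contains all the vertices.

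By biduality, the dual varieties of $\bP(\Sigma')$ and $\bP(\Sigma)$ are distinct. They are irreducible and of the same dimension. Hence, at some smooth point $u\in\Sigma'$, the conormal space $\Pi\subset J_{16}^\vee$ contains a spinor that is not pure. Note that $\bP(\Pi)\cong\bP^4$.

By Facts~\ref{facts}.ii) and~v), the quadrics through $u$ correspond to the isotropic points $[n]\in\bP(J_{10})$. Transversality fails exactly when $n$ annihilates a non-zero element of~$\Pi$. By Fact~\ref{facts}.iii), the non-pure elements of $\Pi$ exclude a set of points $[n]$ of dimension at most four. The pure ones exclude a set of dimension at most $3+4$. As the isotropic points form a quadric of dimension eight, some of them remain.

\step{Second}{Smoothness}
By Kleiman's transversality theorem, a general $Q_\xi$ misses the vertices and meets $Z$ transversally. Thus, $Z_b$ is smooth of pure dimension $11+8-16=3$. The normal bundle of $Q_\xi$ in $\bO$ has determinant $\cO(12-8)$. Hence, the canonical bundle of $Z_b$ is $\cO(-6+4)$.

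\step{Third}{Connectedness}
The cone over each component of $Z_b$ spans a vector space of dimension at least six. Otherwise, in view of its canonical bundle, the component would be a cubic hypersurface in some~$\bP^4$. As $Z_b$ is an intersection of quadrics, it would contain this~$\bP^4$.

Two subspaces of dimension at least six in the quadratic space $J_\xi$ cannot be orthogonal. Therefore, $z(o)\times z'(o)\neq0$ on a dense open subset of $Z_b\times Z_b$. On this subset, $b=[z(o)\times z'(o)]$.

Let $I_2$ be the fibre product of $I$ with itself over a sufficiently small open subset of~$\bO^\vee$. It is smooth of pure dimension $16+6=22$. We have just seen that a dense open subset of $I_2$ injects into $Z\times Z$, which is irreducible of dimension~22. Hence, $I_2$ is irreducible and dominates $Z\times Z$. The first property shows that the general $Z_b$ is connected, for the pairs lying on a common component form an open and closed subset of~$I_2$.

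\step{Fourth}{The degree}
By the second property, Proposition~\ref{conic} applies to two general points of a general~$Z_b$. Their affine tangent spaces are of dimension four and meet inside the one-dimensional space~$W$. Hence, $h^0(Z_b,\cO(1))\geq7$. On a del Pezzo threefold of degree $d$, this number is equal to $d+2$.
\end{proof}

\paragraph{\em The fibration method.}

\begin{ttt}\label{HW}
We will make use of the local-global conjecture (E) for zero-cycles on smooth projective varieties over number fields, as formulated in~\cite{HW}. Only the three statements below are needed.

\smallskip\noindent
i) A rationally connected variety that fulfills the Hasse principle and weak approximation over every finite extension of the base field satisfies (E)~\cite{Li}.

\smallskip\noindent
ii) Let $X\to B$ be a dominant morphism with rationally connected geometric generic fibre, $B$ being $K$-rational. If the fibres over the closed points of a dense open subset satisfy (E), then so does $X$. This is a theorem of Harpaz and Wittenberg~\cite[Corollary~8.4]{HW}.

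\smallskip\noindent
iii) If $X$ satisfies (E), has points everywhere locally, and has only constant Brauer classes, then $X$ has a zero-cycle of degree one, cf.~\cite[\S1]{HW}.
\end{ttt}

\begin{prop}\label{cycle}
Let $K$ be a number field and suppose $S(K)\neq\emptyset$. If $\cT$ has points everywhere locally, then it has a zero-cycle of degree one.
\end{prop}

\begin{proof}
By Corollary~\ref{TZ}, $Z$ has points everywhere locally. Hence, so does~$\bO$. The same is true for $\bO^\vee$, as one sees by taking the product $u\times v$ of two general local points. Both varieties are projective homogeneous spaces under a $K$-form of~$E_6$. By Harder's Hasse principle for such spaces~\cite{Ha}, they have rational points. Consequently, they are $K$-rational~\cite{BT}.

According to Fact~\ref{facts}.v), the fibres of $I\to Z$ are smooth quadrics. For general $[e]\in\bO(K)$, the map $z\mapsto[z(o)\times e]$ defines a rational section. Thus, $I\sim Z\times\bP^8$. Consider the projective bundle
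$$I'=\{(z,b,\eta)\in I\times\bP(V^\vee)\mid\eta(z)=0\}$$
over~$I$. It is stably birational to~$\cT$. By Proposition~\ref{dP} and Bertini's theorem, there is a dense open subset of $B=\bO^\vee\times\bP(V^\vee)$, over which $I'$ is a smooth family of del Pezzo surfaces of degree at least five. Such surfaces fulfill the Hasse principle and weak approximation over every number field, see~\cite{VA}.

Let $X\to B$ be a resolution of singularities of $I'$ that is an isomorphism over this open subset. By \ref{HW}.i) and~ii), $X$ satisfies~(E). Being stably birational to $\cT$, it has points everywhere locally and only constant Brauer classes. Hence, $X$ has a zero-cycle of degree one. On a smooth projective variety, a zero-cycle may be moved into any dense open subset. Therefore, $\cT$ has a zero-cycle of degree one, too.
\end{proof}

\section{Rational points}

\begin{prop}\label{eff}
Suppose that $S(K)\neq\emptyset$. Then every zero-cycle of degree one on $S$ is rationally equivalent to a rational point.
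\end{prop}

\begin{proof}
We use Coray's method, in the form developed by Colliot-Th\'el\`ene~\cite{CT}. Fix $o\in S(K)$ and put $G=\{[x]-[o]\mid x\in S(K)\}\subset A_0(S)$. We have to show that $G=A_0(S)$. Let $\delta\in\CH_0(S)$ be the class cut out by a line.

\step{First}{$G$ is a subgroup}
If $D$ is an effective zero-cycle of degree two, then $\delta-[D]$ is the class of a rational point. This is clear when $D$ is part of the intersection cycle with a $K$-line not contained in~$S$. If $D=2x$, then a general tangent line at $x$ is of this kind. In the remaining case, $D$ lies on a $K$-line in $S$ and is equivalent to some~$2x$.

Applying this twice shows that $[x]+[x']-[x'']$ is the class of a rational point, for all $x,x',x''\in S(K)$. Hence, $G$ is a subgroup. It contains $\delta-3[o]$ and all classes $[D]-2[o]$.

\step{Second}{$A_0(S)$ is annihilated by $3$}
The algebra $E_B$ has a field factor $K'$ of degree one or three. Over $K'$, one index $j$ is Galois invariant and the three skew lines $\lambda_{1j},\lambda_{2j},\lambda_{3j}$ may be blown down. The result is a del Pezzo surface of degree six having a rational point, which is $K'$-rational~\cite{Ma}. Thus $A_0(S_{K'})=0$, and the claim follows by taking norms.

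\step{Third}{Points of degree three}
By \cite[\S3]{CT}, $\CH_0(S)$ is generated by the closed points of degrees one and three. Let $P$ be of degree three. Blow up two general rational points to obtain a del Pezzo surface $S'$ of degree one, and let $o'\in S(K)$ be the image of its anticanonical base point. The linear system $|{-2K_{S'}}|$ is free from base points and of dimension three. By \cite[Propositions~2.1, 2.3, and~2.8]{CT}, we may replace $P$ by an equivalent effective cycle that lies on a smooth member $\Lambda$ of this system.

The curve $\Lambda$ is of genus two. Hence, the divisor $2P+2K_{S'}|_\Lambda$ of degree two is equivalent to an effective divisor~$D$. The class of $-K_{S'}|_\Lambda$ in $\CH_0(S)$ is $2[o']$. Thus, $2[P]=[D]+4[o']$ and
$$2\,([P]-3[o])\in G .$$
By the second step, $[P]-3[o]\in G$.
\end{proof}

\begin{ttt}{\bf Proof of Theorem~\ref{A}.b) and c).}
By part a), all universal torsors having a rational point are stably rational. Under this hypothesis, Colliot-Th\'el\`ene and Sansuc showed that $S(K)/R\to\CH_0(S)$ is injective and that $S(K)/R$ is finite when $K$ is finitely generated over $\mathbb Q$ \cite[Propositions~2.8.12 and~2.8.13]{CS2}. Surjectivity in~b) is Proposition~\ref{eff}.\qed
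\end{ttt}

\begin{ttt}{\bf Proof of Theorem~\ref{B}.}
Let $\cT$ be a universal torsor having points everywhere locally. Evaluation of $\cT$ at closed points, followed by corestriction, defines a homomorphism
$$\theta\colon\CH_0(S)\to H^1(K,T)$$
\cite[Proposition~12]{CS1}. It vanishes on the images of zero-cycles of~$\cT$. By Propositions~\ref{cycle} and~\ref{eff}, there is some $x\in S(K)$ such that $\theta([x])=0$. This means that the fibre of $\cT$ over $x$ has a rational point. The Hasse principle is proven. By Theorem~\ref{A}.a), the smooth variety $\cT$ is stably rational and, therefore, fulfills weak approximation.

Finally, every point of $S(\mathbb A_K)^{\Br}$ lifts to a family of local points on some universal torsor, according to the main theorem of descent theory~\cite[\S3]{CS2}. Approximating this family by a rational point of the torsor and projecting to $S$ shows that $S(K)$ is dense in $S(\mathbb A_K)^{\Br}$.\qed
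\end{ttt}

\begin{ex}
A diagonal surface $ax^3+by^3+cz^3+dw^3=0$ has a Galois invariant triplet, given by the three ways to split the variables into two pairs. Thus, as soon as it has a rational point, the Brauer-Manin set computed over $\mathbb Q$ in~\cite{CKS} is exactly the closure of the set of rational points.
\end{ex}

\begin{ex}
The last example in \cite[section~4]{EJ} is a cubic surface over $\mathbb Q$, on whose lines the Galois group operates through the full group of order~216. According to the computations made there, it has rational points and degenerates to three planes modulo~19. Its Brauer-Manin set consists of the adelic points whose $19$-adic component reduces to a particular one of these planes. By Theorem~\ref{B}, this is the only restriction. Every adelic point fulfilling this single condition is a limit of rational points.
\end{ex}

\end{document}
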